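# Multiplicity one for the Allen–Cahn mountain pass in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a generic metric on a closed manifold of any dimension at least three, Guaraco's Allen–Cahn mountain pass produces a two-sided minimal hypersurface of multiplicity one. There is no curvature assumption, and a singular set of codimension seven is allowed. For arbitrary metrics we describe the components on which multiplicity one can fail. In particular, if $H^1(N;\mathbb Z_2)=0$, the one-parameter width of every metric on $N$ is the area of a minimal boundary counted once.

## 1. Introduction

Let $N$ be a closed connected manifold of dimension $n+1\ge3$ with a smooth metric $g$. Let $W\ge0$ be smooth and even, with $W(\pm1)=0$ and exactly three critical points $-1,0,1$, all nondegenerate. Put
$$E_\varepsilon(u)=\frac1\sigma\int_N \frac\varepsilon2|\nabla u|^2+\frac{W(u)}\varepsilon,\qquad \sigma=\int_{-1}^1\sqrt{2W}.$$
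We consider $E_\varepsilon$ on functions in $H^1(N)$ with values in $[-1,1]$. Paths are continuous in $H^1$, and $[a,b]=\{w:a\le w\le b\}$. A *solution* satisfies $\varepsilon^2\Delta u=W'(u)$. Guaraco's mountain-pass value [Gu] is
$$c_\varepsilon=\inf\{\max_tE_\varepsilon(\gamma_t):\gamma\text{ is a path from }-1\text{ to }1\}>0.$$
As $\varepsilon\to0$ it converges to the width $\omega=\inf\sup_sP(F_s)>0$ (Corollary 3.3; cf. [De]). Here $P$ is perimeter, and the infimum is over $L^1$-continuous families of sets running from $\emptyset$ to $N$.

A *minimal hypersurface* will mean a compact stationary hypersurface, smoothly embedded outside a closed singular set of dimension at most $n-7$. It is *two-sided* if its regular part has a continuous unit normal. Solutions of bounded index at level $c_\varepsilon$ subconverge to minimal hypersurfaces with integer multiplicities. The question is whether these multiplicities equal one.

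### Previous results

* For bumpy metrics and $3\le n+1\le7$, Bellettini [B1] proved multiplicity one for a modified mountain pass, optimised over its endpoints.
* In these dimensions, multiplicity one for bumpy metrics is now known for all solutions of bounded energy and index. This is due to Chodosh–Mantoulidis [CM] in dimension 3, Florit-Simon–Serra [FS] in dimension 4, and Liu–Luo–Wang–Wei–Wei–Wu [LLW] up to dimension 7.
* The Almgren–Pitts counterpart in dimensions 3 to 7 is due to Zhou [Z2]. Li–Wang [LW] proved that in dimension 8 minimal hypersurfaces are generically smooth and nondegenerate, and so extended generic min-max results to that dimension.
* In all dimensions, Bellettini [B2] proved multiplicity one for the mountain pass when $\operatorname{Ric}>0$; see also [Z1]. Without a curvature assumption, Chodosh–Liokumovich–Spolaor [CLS] realised $\omega$ with multiplicities at most two.

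All the generic results above rely on smoothness of the limit. I know of no generic multiplicity-one theorem in dimensions $n+1\ge9$.

### New results

**Definition.** A *bypass* of a solution $u$ is a path from some $a\le u$ to some $b\ge u$ which stays in $[a,b]$ and on which $E_\varepsilon<E_\varepsilon(u)$. A solution of energy $c_\varepsilon$ is *essential* if it has no bypass and lies on a nondecreasing path from $-1$ to $1$ on which $E_\varepsilon\le c_\varepsilon$.

Essential solutions exist for every $g$ and $\varepsilon$, and have index at most one (Proposition 3.2).

**Theorem A.** *In every dimension $n+1\ge3$ there is a residual set of smooth metrics $g$ on $N$ with the following properties.*

1. *Every limit varifold of essential solutions, as $\varepsilon\to0$, has multiplicity one. Its support is a two-sided minimal hypersurface of area $\omega$ which bounds an open set.*
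2. *There is an open set $I_g\subset(0,\infty)$, containing all sufficiently small positive rationals, such that for $\varepsilon\in I_g$ the solution of energy $c_\varepsilon$ is unique up to sign. Thus, as $\varepsilon\to0$ in $I_g$, conclusion 1 holds for every choice of solutions at level $c_\varepsilon$.*

Write $\mathbf M$ for area (mass) and $|G|$ for volume. A mod 2 cycle $T$ is a *local minimiser* if $\mathbf M(T+\partial G)\ge\mathbf M(T)$ whenever $|G|$ is sufficiently small.

**Theorem B.** *Let $g$ be any metric and $n+1\ge3$. Let $\sum q_jM_j$ be a limit of essential solutions, with the $M_j$ connected and disjoint. Then $q_j\le2$. If $q_j=2$, one of the following holds.*

1. *$M_j$ is one-sided and is a local minimiser.*
2. *$M_j$ is two-sided, and every neighbourhood of $M_j$ contains a minimal hypersurface $\Sigma$ which is disjoint from $M_j$, has the same area, and is a local minimiser. Moreover $M_j\cup\Sigma$ bounds a region in that neighbourhood.*

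**Corollary C.** *If $H^1(N;\mathbb Z_2)=0$, for instance if $N$ is simply connected, then for every metric there is an open set whose boundary is a two-sided minimal hypersurface of area exactly $\omega$.*

Compared with [B1], Theorem A removes both the dimension restriction and the need to modify the mountain pass. To my knowledge Corollary C is new even in low dimensions. By contrast, Wang–Zhou [WZ] found non-generic metrics forcing multiplicity two for the second width of spheres and for the first width of projective spaces.

We claim nothing about multi-parameter min-max, arbitrary solutions of bounded index, or the modified level of [B1]. For $n=2$, Theorem A(1) is quoted from [CM, LLW].

**Method.** The absence of a bypass survives in the limit as a statement about sets of finite perimeter (Sections 4–5). We analyse that statement without Jacobi fields (Sections 6–7). A Baire argument which tolerates singularities then replaces bumpiness (Section 8).

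Several ideas are borrowed. Nested sweepouts and surgery by constrained minimisers come from [CL, CLS]. Our monotonisation adapts an argument of Bienstock–Seymour [BS] on graph searching. Opening a hole in a doubled hypersurface goes back to [Z1, KMN, B1, B2].

## 2. Tools

We use the standard theory of sets of finite perimeter [Ma], ignoring null sets. The set of density-zero points of $F$ is $F^{(0)}$. Given $\varepsilon_i\to0$, write $E(w_i)=E_{\varepsilon_i}(w_i)$, and write $w_i\to F$ if $w_i\to2\chi_F-1$ in $L^1$. For fixed $\varepsilon$, sublevel sets of $E=E_\varepsilon$ are compact in $L^1$, and
$$E(f\vee h)+E(f\wedge h)=E(f)+E(h).\tag{1}$$
We use four known facts.

**(F1) $\Gamma$-convergence** [Mo]. Sequences of bounded energy subconverge to sets. If $w_i\to F$, then $\liminf E(w_i)\ge P(F)$. Every $F$ has a *recovery sequence* $y_i\to F$ with $E(y_i)\to P(F)$. If $F$ contains a neighbourhood of a compact set $K$, the usual construction with truncated profiles gives $y_i=1$ on a fixed neighbourhood of $K$.

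**(F2) Limits of solutions** [HT, TW, Wi, Gu]. Let $u_i$ be solutions of bounded energy and index. Along a subsequence, $u_i\to\Omega$ and the associated varifolds converge to $V=\sum q_jM_j$. The $M_j$ are finitely many disjoint connected minimal hypersurfaces, and $q_j\in\mathbb N$. The energy measures converge to $\|V\|$. We may take $\Omega$ open, with boundary (and, up to a null set, reduced boundary) the union of the $M_j$ with $q_j$ odd.

**(F3) Maximum principle** [Il]. A connected minimal hypersurface has connected regular part. Two stationary hypersurfaces in an open set whose intersection is $\mathcal H^{n-2}$-null are disjoint.

We need the following consequence. Let $M$ be a connected minimal hypersurface. Suppose $A$ minimises perimeter in small balls near $M$, and its open representative misses $M$. Then *either $M\cap\partial A=\emptyset$ or $M\subset\partial A$*. Indeed, if they meet, they meet at a point regular for both. By Hopf's maximum principle, such points form an open and closed subset of the connected set $\operatorname{Reg}M\setminus\operatorname{Sing}\partial A$.

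**(F4) The parabolic flow.** The time-one map $\Phi$ of $\partial_tw=\Delta w-\varepsilon^{-2}W'(w)$ is continuous from $L^1$ to $C^2$. It satisfies $E(\Phi w)\le E(w)$, with equality only if $w$ is a solution. If $f\le h$ and $f\ne h$, then $\Phi f<\Phi h$ everywhere.

### Perimeter with a thin obstacle

A *cycle* is a mod 2 $n$-cycle of finite mass, identified with a rectifiable set. Minimal hypersurfaces are cycles. For a cycle $T$ we use De Giorgi's functional [DCP]
$$Q_T(F)=P(F)+2\mathcal H^n(T\cap F^{(0)}).$$
In a small ball, $T=\partial A$ for some set $A$. There the measure defining $Q_T(F)$ equals
$$|D\chi_{A\setminus F}|+|D\chi_{A\cup F}|.\tag{2}$$
This is clear off $T$. At almost every point of $T$, both measures have weight $2$, $1$ or $0$ according as $F$ has density $0$, $\frac12$ or $1$. The same count gives
$$Q_T(F)\le\mathbf M(T)+\mathbf M(T+\partial F).\tag{3}$$
By (2) and a partition of unity, $Q_T$ is submodular:
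$$Q_T(F\cup F')+Q_T(F\cap F')\le Q_T(F)+Q_T(F').$$
For the same reason $Q_T(F)$ is jointly lower semicontinuous in $(g,T,F)$. Here $T_k\to T$ means $T_k=T+\partial G_k$ with $|G_k|\to0$.

**Lemma 2.1 (cutting).** *Let $O$ be open and $O'\subset O$ compact. Let $H$ minimise $P$ subject to $F\setminus O\subset H\subset F$. If $|F\cap O|$ is small enough, depending only on $O,O',g$, then $|H\cap O'|=0$.*

*Proof.* Fix a small $r$ with $B_{2r}(x)\subset O$ for all $x\in O'$, and let $v(t)=|H\cap B_t(x)|$. Comparison with $H\setminus B_t(x)$ and the isoperimetric inequality give $cv^{n/(n+1)}\le2v'$ for a.e. $t<2r$. So $v(r)>0$ would imply $|F\cap O|\ge v(2r)\ge c'r^{n+1}$. ∎

In particular, let $\Sigma$ be a minimal hypersurface. Any set $G$ of small enough volume can be *cut down* to a prescribed neighbourhood of $\Sigma$, without changing it near $\Sigma$ or increasing its perimeter. Neither $Q_\Sigma(G)$ nor $\mathbf M(\Sigma+\partial G)$ increases.

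**Lemma 2.2.** *A connected two-sided minimal hypersurface $M$ is the relative boundary of a set in some neighbourhood of $M$. If $H^1(N;\mathbb Z_2)=0$, all minimal hypersurfaces are two-sided.*

*Proof.* The germs of sets $A$ with $\partial A=M$ form a double cover $\pi:\hat N\to N$. Over a regular point of $M$, such a germ is a choice of unit normal. If $M$ is two-sided, $\pi^{-1}(\operatorname{Reg}M)$ is disconnected. By (F3), so is $\pi^{-1}(M)$. Hence $\pi$ is trivial over $M$, and therefore over a neighbourhood of $M$. If $H^1(N;\mathbb Z_2)=0$, then $\pi$ is trivial over $N$. ∎

## 3. Essential solutions

**Lemma 3.1 (interpolation).** *Given $L,\eta>0$, there are $\theta,\varepsilon_0>0$ with the following property. If $\varepsilon<\varepsilon_0$, $E(f),E(h)\le L$ and $\|f-h\|_{L^1}\le\theta$, then $f$ and $h$ are joined by a path in $[f\wedge h,f\vee h]$ on which $E\le\max\{E(f),E(h)\}+\eta$.*

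*Proof.* Let $z$ minimise $E$ in $[f\wedge h,f\vee h]$. By symmetry it suffices to join $f$ to $z$. For $\chi:N\to[0,1]$ with $|\nabla\chi|\le1/\varepsilon$, put
$$w=\chi z+(1-\chi)f,\qquad w'=\chi f+(1-\chi)z.$$
Convexity of $|\cdot|^2$, Young's inequality and the bound on $W''$ give, for any $\kappa>0$,
$$E(w)+E(w')\le(1+\kappa)\big(E(f)+E(z)\big)+\frac{C_\kappa}\varepsilon\int_{\{0<\chi<1\}}|f-z|^2.$$
We have $E(w')\ge E(z)$ and $|f-z|^2\le2|f-h|$. Taking $\kappa=\eta/4L$ gives
$$E(w)\le E(f)+\frac\eta2+\frac{2C_\kappa}\varepsilon\int_{\{0<\chi<1\}}|f-h|.\tag{4}$$

Cover $N$ by small balls $B_r(x_1),\dots,B_r(x_J)$, let $\varepsilon_0=r$, and put
$$\chi_{j,t}=\min\{1,(t-\operatorname{dist}(x_j,\cdot))_+/\varepsilon\}.$$
For $t\le3r$ the shell $\{0<\chi_{j,t}<1\}$ has volume at most $C\varepsilon r^n$. By averaging, choose $t_j\in[2r,3r]$ such that the integral of $|f-h|$ over the corresponding shell is at most $\varepsilon\theta/r$. The cutoffs
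$$\chi_{1,t_1}\vee\dots\vee\chi_{j-1,t_{j-1}}\vee\chi_{j,t},\qquad 0\le t\le t_j,\quad j=1,\dots,J,$$
run continuously from $0$ to $1$. Along them the last term of (4) is at most $CC_\kappa(r^n+J\theta/r)$. Choose first $r$ and then $\theta$ small. ∎

**Proposition 3.2.** *For every $g$ and $\varepsilon$ there is an essential solution. Every essential solution has index at most one.*

*Proof.* Write $c=c_\varepsilon$.

*Step 1: a nondecreasing optimal path.* Fix $k$. Discretising a nearly optimal path gives $w_0=-1,w_1,\dots,w_J=1$ with
$$E(w_j)\le c+1/k,\qquad \int(w_j-w_{j-1})_+\le1/k.$$
Among such sequences of this length, minimise $\sum E(w_j)$. Among the minimisers, minimise $\sum\int w_j$.

Let $1<j<J$. Replacing $w_j$ by $w_{j-1}\vee w_j$ preserves the integral constraints, so $E(w_{j-1}\vee w_j)\ge E(w_j)$. By (1), $E(w_{j-1}\wedge w_j)\le E(w_{j-1})$. Replacing $w_{j-1}$ by $w_{j-1}\wedge w_j$ also preserves the constraints. The second minimisation therefore forces $w_{j-1}\le w_j$.

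So the sequence is nondecreasing, with steps of $L^1$-size at most $1/k$. Parametrise it by $\int w_j$ and let $k\to\infty$. The Arzelà–Ascoli argument gives a nondecreasing $L^1$-continuous family from $-1$ to $1$ with $E\le c$. Applying $\Phi$ gives a nondecreasing path $\gamma^0$, continuous in $C^2$, with $E\le c$.

Call a point of energy $c$ on a path a *peak*. Call a path $\gamma$ from $-1$ to $1$ *good* if $E\le c$ on it, and each peak $\gamma_t$ is a solution satisfying $\gamma_s\le\gamma_t\le\gamma_{s'}$ for $s\le t\le s'$. Every good path has a peak, by the definition of $c$. By (F4), $\gamma^0$ is good. Its set $Z$ of peaks is compact in $C^2$.

*Step 2: uniform bypasses.* Suppose for contradiction that every $u\in Z$ has a bypass. After applying $\Phi$, its endpoints are continuous and satisfy $a<u<b$. It is then a bypass for all nearby elements of $Z$. By compactness there is $\delta>0$ such that every $u\in Z$ has a bypass with $E\le c-\delta$. Let $d_0>0$ be the $L^1$-distance between the disjoint compact sets $Z$ and $\{E\le c-\delta\}$.

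*Step 3: surgery.* Let $\gamma$ be a good path with all its peaks in $Z$. Let $u=\gamma_{t_0}$ be a peak, and let $\beta$ be a bypass from $a$ to $b$ as in Step 2. Let $z^-$ minimise $E$ in $[a,u]$, and let $z^+$ minimise $E$ in $[u,b]$. By (1) and minimality,
$$\begin{aligned}E(w\vee z^+)&\le E(w)&&\text{if }w\ge u,&\qquad E(w\wedge z^+)&\le E(w)&&\text{if }w\le b,\\ E(w\wedge z^-)&\le E(w)&&\text{if }w\le u,&\qquad E(w\vee z^-)&\le E(w)&&\text{if }w\ge a.\end{aligned}$$
Concatenate the three paths
$$\gamma_t\wedge z^-\ \ (t\le t_0),\qquad(\beta\wedge z^+)\vee z^-,\qquad\gamma_t\vee z^+\ \ (t\ge t_0).$$
The result $\tilde\gamma$ joins $-1$ to $1$ with $E\le c$. Its middle part lies in $[z^-,z^+]$ and has $E\le c-\delta$.

Suppose $\gamma_t\vee z^+$ is a solution of energy $c$. Then $\gamma_t$ is a peak, hence a solution. By (F4), either $\gamma_t\vee z^+=\gamma_t$ or $\gamma_t\vee z^+>\gamma_t$ everywhere. In the second case $\gamma_t\vee z^+=z^+$, whose energy is too low. Thus $\gamma_t\ge z^+$. It follows that $\gamma_t$ lies above the earlier part of $\tilde\gamma$ and below the later part, and that
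$$\|\gamma_t-u\|_{L^1}\ge\|z^+-u\|_{L^1}\ge d_0.$$
The first part of $\tilde\gamma$ is treated symmetrically.

Hence $\Phi\tilde\gamma$ is good, and its peaks are peaks of $\gamma$ at distance at least $d_0$ from $u$. Iterating from $\gamma^0$ produces an infinite $d_0$-separated subset of $Z$, which is impossible. So some $u\in Z$ is essential.

*Step 4: index.* Suppose an essential $u$ has index at least two. Note that $|u|<1$. Take independent eigenfunctions $\phi_1>0$ and $\phi_2$ with negative eigenvalues, scaled so that $|\phi_2|\le\phi_1$. For small $s>0$, the polygonal path through $u-s\phi_1$, $u+s\phi_2$, $u+s\phi_1$ is a bypass, a contradiction. ∎

**Corollary 3.3.** $c_\varepsilon\to\omega$.

*Proof.* Discretise a nearly optimal family of sets, take recovery sequences, and join them by Lemma 3.1. This gives $\limsup c_\varepsilon\le\omega$. Conversely, parametrise the nondecreasing optimal paths by $\int w$. They are then uniformly Lipschitz in $L^1$. By (F1) and Arzelà–Ascoli, a subsequence converges to a continuous family of sets with $P\le\liminf c_\varepsilon$. ∎

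## 4. Passing to the limit

In Sections 4–7 the metric is arbitrary. Fix essential solutions $u_i$ converging to $\Omega$ and $V=\sum q_jM_j$ as in (F2). Let $S^+$ be the union of the components of even multiplicity outside $\overline\Omega$. Let $S^-$ be the union of those inside $\Omega$. Put $Q=Q_{S^+}$. We have
$$\omega=\sum q_j\mathbf M(M_j)\ge P(\Omega)+2\mathbf M(S^+)+2\mathbf M(S^-).\tag{5}$$

The compact set $K=\overline\Omega\cup S^+$ has open neighbourhoods $K_k$ with
$$|K_k\setminus\Omega|\to0,\qquad\limsup P(K_k)\le Q(\Omega)=P(\Omega)+2\mathbf M(S^+).\tag{6}$$
To see this, cover the singular set by finitely many open balls with $\sum r_j^n$ small, and add $\{\operatorname{dist}(\cdot,K)<\tau\}$. For small $\tau$, the boundary outside the balls lies in parallel hypersurfaces over a fixed compact part of the regular set. There is one sheet over $\partial\Omega$ and there are two over $S^+$.

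**Lemma 4.1.** *For each $F\supset\Omega$ there are $b_i\ge u_i$ with $b_i\to F$ and $\limsup E(b_i)\le Q(F)$.*

*Proof.* Suppose first that $F$ contains a neighbourhood of $K$. Take a recovery sequence $y_i$ equal to $1$ on a fixed neighbourhood of $K$. The energy of $u_i$ outside that neighbourhood tends to zero, so $b_i=y_i\vee u_i$ works. In general,
$$Q(F\cup K_k)\le Q(F)+P(K_k)-Q(F\cap K_k)\le Q(F)+o(1),$$
by submodularity, (6) and lower semicontinuity. Apply the first case to $F\cup K_k$ and diagonalise. ∎

Applying the lemma to $u_i$ and to $-u_i$ gives $a_i\le u_i\le b_i$, all converging to $\Omega$, with
$$\limsup E(a_i)\le P(\Omega)+2\mathbf M(S^-),\qquad\limsup E(b_i)\le P(\Omega)+2\mathbf M(S^+).$$
If both bounds were less than $\omega$, Lemma 3.1 would give a bypass of $u_i$ for large $i$. The solutions $-u_i$ are also essential, so we may assume that the second bound is at least $\omega$. Then (5) gives
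$$q_j\le2,\qquad S^-=\emptyset,\qquad Q(\Omega)=\omega.\tag{7}$$
If $S^+=\emptyset$, then $V$ has multiplicity one. **Assume from now on that $S^+\ne\emptyset$.** Keep the sequence $a_i$, which now satisfies $E(a_i)\to P(\Omega)<\omega$.

**Lemma 4.2.** *If $w_i\ge u_i$ and $w_i\to F$, along any subsequence, then $\liminf E(w_i)\ge Q(F)$.*

*Proof.* Fix $0<\eta<\omega-P(\Omega)$. Let $z_i\ge u_i$ be given by Lemma 4.1 for $K_k$. If $k$ is large, $w_i\wedge z_i\ge u_i$ is $L^1$-close to $a_i$ for large $i$. Hence $\liminf E(w_i\wedge z_i)\ge\omega-\eta$, since otherwise Lemma 3.1 gives a bypass. By (1) and (F1),
$$\liminf E(w_i)\ge P(F\cup K_k)+\omega-\eta-P(K_k).$$
Now $P(F\cup K_k)=Q(F\cup K_k)$. Let $k\to\infty$, using (6), (7) and lower semicontinuity, and then let $\eta\to0$. ∎

For $\delta>0$, let $\theta(\delta)$ be one third of the constant $\theta$ in Lemma 3.1 for $L=\omega+1$ and $\eta=\delta/2$. Call two sets $H,H'$ *adjacent below $\ell$* if, for some $\delta>0$,
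$$P(H),P(H')\le\ell-\delta\qquad\text{and}\qquad|H\triangle H'|\le\theta(\delta).$$
A *chain below $\ell$* is a finite sequence of sets in which consecutive members are adjacent below $\ell$. An $L^1$-continuous family on a compact interval with $\sup P<\ell$ contains a chain joining its endpoints.

**Proposition 4.3.**

(a) *There is a nondecreasing $L^1$-continuous family $F_s$, $0\le s\le1$, with $F_0=\Omega$, $F_1=N$ and $Q(F_s)\le\omega$.*

(b) *If $F\supset\Omega$ and $Q(F)<\omega$, then no chain below $\omega$ joins $\Omega$ to $F$ through sets $H$ with $\Omega\subset H\subset F$.*

*Proof.* (a) Parametrise the nondecreasing path from $u_i$ to $1$ affinely by $\int w$. Pass to a limit as in Corollary 3.3 and apply Lemma 4.2.

(b) Suppose there is such a chain. Take $b_i\to F$ from Lemma 4.1. For a member $H$ of the chain, take a recovery sequence $y_i$ and put $h_i=(y_i\wedge b_i)\vee a_i$. Then $h_i\in[a_i,b_i]$ and $h_i\to H$. By (1),
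$$E(h_i)=E(y_i)+\big[E(b_i)-E(y_i\vee b_i)\big]+\big[E(a_i)-E(y_i\wedge a_i)\big].$$
Both brackets are at most $o(1)$, the first by Lemma 4.2 and the second by (F1). So $\limsup E(h_i)\le P(H)$.

For large $i$, Lemma 3.1 joins the functions belonging to consecutive members of the chain. It also joins $a_i$ to the first of them and the last to $b_i$, since those $L^1$-distances tend to zero. All these paths lie in $[a_i,b_i]$, with energy bounded by a constant less than $\omega$. Together they form a bypass of $u_i$, a contradiction. ∎

## 5. Reduction to one component

Fix a component $M$ of $S^+$. Put $m=\mathbf M(M)$ and $d=\operatorname{dist}(\cdot,M)$. Let $U=\{d<R\}$, where $R$ is any number so small that $\overline U$ misses $\overline\Omega$ and the other components.

**Proposition 5.1.**

(a) *There is a nondecreasing $L^1$-continuous family $G_s\Subset U$, $0\le s\le1$, with $G_0=\emptyset$, $|G_1|>0$ and $Q_M(G_s)\le2m$.*

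(b) *If $G\subset U$ and $Q_M(G)<2m$, then no chain below $2m$ joins $\emptyset$ to $G$ through subsets of $G$.*

*Proof.* For $H\subset U$ we have
$$Q(\Omega\cup H)=\omega-2m+Q_M(H),\qquad P(\Omega\cup H)\le\omega-2m+P(H).$$
So (b) follows from Proposition 4.3(b).

For (a), let $I$ be the set of $s$ with $\mathcal H^n(M\cap F_s^{(0)})=m$. It is an interval containing $0$. Put $s^*=\sup I$ and $F^*=F_{s^*}$.

*Step 1: $s^*\in I$.* For $s\in I$,
$$P(F_s)\le Q_{S^+\setminus M}(F_s)\le\omega-2m.\tag{8}$$
By lower semicontinuity this also holds at $s^*$. So the family $F_s$, $s\le s^*$, contains a chain below $\omega$, and Proposition 4.3 gives $Q(F^*)=\omega$. Comparing with (8) shows that $s^*\in I$. In particular $s^*<1$.

*Step 2: $F^*$ misses a neighbourhood of $M$.* Let $B\subset U$ be a ball with $P(B)\le m$ and $|B|\le\theta(m)$. Suppose $F\triangle F^*\Subset B$ and $P(F)<P(F^*)$. Since $M$ already contributes the full amount $2m$ to $Q(F^*)$, we get $Q(F)<\omega$.

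The sets $F_s\setminus B$, $s\le s^*$, lie between $\Omega$ and $F$ and have perimeter at most $\omega-m$. The last of them is adjacent to $F$ below $\omega$. This contradicts Proposition 4.3(b).

Thus $F^*$ minimises perimeter in small balls of $U$. It has density zero almost everywhere on $M$. So its open representative misses $M$ and, by the density estimates for minimisers, $M\not\subset\partial F^*$. By (F3), $F^*$ misses $\{d<3r\}$ for some $0<r<R/3$.

*Step 3: localisation.* Take $s_1>s^*$ close to $s^*$, and put $O=\{r<d<2r\}$. Let $H$ minimise $P$ subject to $F_{s_1}\setminus O\subset H\subset F_{s_1}$. Then $F^*\subset H$. By Lemma 2.1, $H$ misses a neighbourhood of $\{d=3r/2\}$.

For $s\in[s^*,s_1]$, the set $F_s\cup H$ is a competitor for $H$. Submodularity gives $P(F_s\cap H)\le P(F_s)$. These two sets agree outside $O$, so $Q(F_s\cap H)\le\omega$. Split $F_s\cap H$ into its part $G_s$ in $\{d<3r/2\}$ and the remainder $R_s\supset F^*$. Then
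$$Q(R_s)+Q_M(G_s)-2m=Q(F_s\cap H)\le\omega.$$

If $Q(R_s)<\omega$, then $P(R_s)\le\omega-2m$. Provided $|F_{s_1}\setminus F^*|\le\theta(2m)$, the set $R_s$ is then adjacent to $F^*$ below $\omega$. Appending it to the chain from Step 1 contradicts Proposition 4.3(b). Therefore $Q_M(G_s)\le2m$.

Finally, $G_{s^*}=\emptyset$. Also $|G_{s_1}|>0$, because $G_{s_1}=F_{s_1}$ near $M$ and $s_1\notin I$. Reparametrise by $[0,1]$. ∎

From now on, "adjacent" means adjacent below $2m$. Fix once and for all a reference metric on $N$, with volume $|\cdot|_0$. Call a cycle $T$ *thickenable* if for every sufficiently small $s>0$ there is a set $G$ with
$$|G|_0=s,\qquad Q_T(G)\le2\mathbf M(T).\tag{9}$$
By Proposition 5.1(a), $M$ is thickenable.

## 6. Two-sided components

**Proposition 6.1.** *Suppose $M$ is two-sided and $R$ is small. Then $U$ contains a minimal hypersurface $\Sigma$ of area $m$, disjoint from $M$, such that $M\cup\Sigma$ bounds a region in $U$. Moreover $\Sigma$ is a thickenable local minimiser, and $Q_\Sigma(G)\ge2m$ for all $G$ contained in some neighbourhood of $\Sigma$.*

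*Proof.* By Lemma 2.2, $U\setminus M$ is the disjoint union of open sets $A^+$ and $A^-$, each with relative boundary $M$. Write $P_U$ for perimeter in $U$, and put
$$A_s^\pm=A^\pm\setminus G_s,\qquad\alpha^\pm(s)=P_U(A^\pm_s)-m.$$
The functions $\alpha^\pm$ are lower semicontinuous and vanish at $0$. By (2), $\alpha^++\alpha^-\le0$. We repeatedly use the following observation, valid for either sign.

> $(*)$ Suppose $A'\subset A^\pm$, $A^\pm\setminus A'\Subset U$ and $P_U(A')=m-\delta$ with $\delta>0$. If $\sup_{[0,t]}\alpha^\pm<\delta$, then $A^\pm_t\setminus A'$ is not adjacent to $\emptyset$.

Indeed, $G=A^\pm\setminus A'$ has $Q_M(G)=2m-\delta$. The subsets $A_s^\pm\setminus A'$ of $G$, for $0\le s\le t$, form a continuous family starting at $G$, and
$$P(A_s^\pm\setminus A')\le P_U(A_s^\pm)+P_U(A')=2m-\delta+\alpha^\pm(s).\tag{10}$$
So $(*)$ follows from Proposition 5.1(b).

*Step 1: $\alpha^+=\alpha^-=0$.* It suffices to show that both are nonnegative. Otherwise let $-\delta<0$ be the minimum of $\min(\alpha^+,\alpha^-)$. Let $s>0$ be the first time it is attained, say by $\alpha^+$. For $t<s$, lower semicontinuity gives
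$$\sup_{[0,t]}\alpha^\pm\le-\min_{[0,t]}\alpha^\mp<\delta.$$
Apply $(*)$ with $A'=A_s^+$. As $t\uparrow s$ we have $|A_t^+\setminus A_s^+|\to0$, so non-adjacency and (10) force $\alpha^+(t)\to\delta$. Hence $\alpha^-(t)\to-\delta$, and so $\alpha^-(s)=-\delta$. The same argument with the other sign now gives $\alpha^-(t)\to\delta$, a contradiction.

Choose a sign for which $|A^\pm\cap G_1|>0$ and drop it from the notation. Reparametrise so that $|A\setminus A_t|>0$ for all $t>0$. The hypothesis on $\alpha$ in $(*)$ now always holds. Taking $t=1$ in $(*)$ gives
$$P_U(A')\ge m\qquad\text{whenever }A_1\subset A'\subset A.\tag{11}$$

*Step 2: each $A_t$ minimises perimeter in small balls.* Let $B\Subset U$ be a ball with $|B|\le\theta(m)$ and $P(A;B),P(A_t;B)\le m/2$. Suppose $A'\triangle A_t\Subset B$ and $P_U(A')<m$. The sets $A_t\triangle A'$ and $A_t\setminus A'$ have perimeter at most $P(A_t;B)+P(A';B)\le m$. So both are adjacent to $\emptyset$.

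If $t=0$, then $G=A\triangle A'$ has $Q_M(G)<2m$ by (3). This contradicts Proposition 5.1(b).

If $t>0$, the case $t=0$ gives $P_U(A'\cup A)\ge m$, and hence $P_U(A'\cap A)\le P_U(A')$. We may therefore assume $A'\subset A$, and then $(*)$ is contradicted.

*Step 3: conclusion.* By Steps 1 and 2 and regularity of perimeter minimisers, $\Sigma_t=U\cap\partial A_t$ is a minimal hypersurface of area $m$. If $M\subset\Sigma_t$, equality of areas gives $\partial(A\setminus A_t)=0$, which is impossible for $t>0$. By (F3), $\Sigma_t\cap M=\emptyset$ for $t>0$.

As $t\to0$, the cycles $\Sigma_t$ converge to $M$ with constant mass. They therefore converge as measures and, by the monotonicity formula, in Hausdorff distance. Fix $t>0$ so small that $\Sigma=\Sigma_t$ lies in the open set $D=A\setminus\overline{A_1}$. Then $M\cup\Sigma$ bounds $A\setminus A_t$.

For $G\subset D$, the sets $A_t\triangle G$, $A_t\cup G$ and $A_t\setminus G$ lie between $A_1$ and $A$. By (11) and (2),
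$$\mathbf M(\Sigma+\partial G)\ge m,\qquad Q_\Sigma(G)\ge2m.$$
Cutting down to $D$ shows that $\Sigma$ is a local minimiser. By (3), the sets $A_t\setminus A_s$, $t\le s\le1$, show that it is thickenable. ∎

## 7. One-sided components

We first show that a set which lowers $Q_M$ must be thick near every regular point. Otherwise a hole could be opened there.

**Lemma 7.1.** *Let $\mathcal C\subset\operatorname{Reg}M$ be compact. There are $\kappa,r_0,v_0>0$ with the following property. Suppose $G\subset U$, $|G|\le v_0$ and $Q_M(G)=2m-\delta$ with $\delta>0$. Then for each $x\in\mathcal C$ there is $r\in(0,r_0]$ with*
$$|G\cap B_r(x)|\ge\kappa r^{n+1}\qquad\text{and}\qquad r^n\ge\kappa\delta.$$

*Proof.* Choose $r_0$ so that, for $x\in\mathcal C$, $M$ is a smooth disc in $B_{2r_0}(x)$ bounding a set $A$ there. Extend its outer normal to a unit field $Y$ with uniformly bounded derivative. For $r\le r_0$ write $B_r=B_r(x)$, $\varrho=\operatorname{dist}(x,\cdot)$ and $\zeta=(1-\varrho/r)_+$. Let $\mu$ be the measure defining $Q_M(G)$.

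For almost every $r$, the divergence theorem for $\varrho\nabla\varrho/r$ on $G\cap B_r$ gives
$$\mathcal H^n(G\cap\partial B_r)\le\int_{B_r}(1-\zeta)\,d|D\chi_G|+\frac Cr|G\cap B_r|.$$
Since $|D\chi_G|\le\mu$, it follows that
$$P(G\setminus B_r)\le Q_M(G)-\int\zeta\,d\mu+\frac Cr|G\cap B_r|.$$
By (2),
$$\int\zeta\,d\mu\ge\int_{A\setminus G}\operatorname{div}(\zeta Y)\ge\int_M\zeta-\frac Cr|G\cap B_r|.$$
Therefore, with $c,C>0$ independent of $x$, $r$ and $G$,
$$P(G\setminus B_r)\le2m-\delta-cr^n+\frac Cr|G\cap B_r|.\tag{12}$$
By lower semicontinuity this holds for all $r\in(0,r_0]$.

If $v_0$ is small, (12) shows that $G\setminus B_{r_0}$ is adjacent to $\emptyset$. By Proposition 5.1(b), the continuous family $G\setminus B_r$, $0\le r\le r_0$, cannot have perimeter at most $2m-\delta/2$ throughout. So for some $r>0$,
$$\frac Cr|G\cap B_r|\ge cr^n+\frac\delta2.$$
Since $|B_r|\le Cr^{n+1}$, both conclusions follow. ∎

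**Proposition 7.2.** *If $M$ is one-sided, it is a local minimiser.*

*Proof.* Suppose $|G_k|\to0$ and $\mathbf M(M+\partial G_k)<m$. After cutting down, $G_k\subset U$. Choose a loop $\Gamma\subset\operatorname{Reg}M$ along which the normal reverses. Let $O\Subset U\setminus\operatorname{Sing}M$ be a thin neighbourhood of $\Gamma$.

Near $\overline O$, the field $\nabla d$ is smooth up to $M$ from each side, with divergence bounded by some $\Lambda>0$. For $G\subset O$, the divergence theorem on $G\setminus M$ gives
$$\mathcal H^n(\partial^*G\cap M)\le\mathcal H^n(\partial^*G\setminus M)+\Lambda|G|.$$
Equivalently,
$$\mathbf M(M+\partial G)\ge m-\Lambda|G|\qquad\text{for }G\subset O.\tag{13}$$

We regularise by penalisation, as in [CiL]. Let $G_k'$ minimise
$$\mathbf M(M+\partial G)+2\Lambda|G\triangle G_k|$$
subject to $G\triangle G_k\subset O$. The minimum is less than $m$, so $P(G_k')\le2m$. Any subsequential limit $G_\infty$ lies in $O$ and satisfies $\mathbf M(M+\partial G_\infty)+2\Lambda|G_\infty|\le m$. By (13) it is null. Thus $|G_k'|\to0$.

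The cycles $M+\partial G_k'$ converge to $M$, and their masses converge to $m$. In $O$ their generalised mean curvature is bounded by $2\Lambda$. By Allard's regularity theorem [Al], near $\Gamma$ they are graphs of sections $\xi_k$ of the normal bundle of $M$, with $\xi_k\to0$ in $C^1$. Since $|G_k'|\to0$, the set $G_k'$ coincides there with the region between $M$ and the graph.

The normal reverses along $\Gamma$, so $\xi_k$ vanishes at some $x_k\in\Gamma$. Hence
$$\sup_{0<r\le r_0}r^{-n-1}|G_k'\cap B_r(x_k)|\to0.$$
But $Q_M(G_k')<2m$ by (3). This contradicts Lemma 7.1 with $\mathcal C=\Gamma$. ∎

**Proof of Theorem B.** Combine (7) with Propositions 6.1 and 7.2. ∎

**Proof of Corollary C.** Take a limit of essential solutions, normalised as in (7). By Lemma 2.2 its components are two-sided. Apply Proposition 6.1 in disjoint neighbourhoods of the double components, and add the resulting regions to $\Omega$. Each $2M$ is replaced by a disjoint union $M\cup\Sigma$ of the same total area. ∎

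## 8. Generic multiplicity one

The next lemma replaces the bumpy metrics theorem. It says that, generically, a local minimiser which can be thickened at no cost can be thickened with a quantitative gain.

**Lemma 8.1.** *There is a residual set $\mathcal G_1$ of metrics with the following property. Let $g\in\mathcal G_1$, and let $\Sigma$ be a minimal hypersurface which is a thickenable local minimiser. Let $O$ be a neighbourhood of $\Sigma$, and let $\rho\ge0$ be smooth with zero set $\Sigma$. Then there are $\lambda>0$ and sets $G_k\subset O$ with $|G_k|\to0$ and*
$$0<\lambda\int_{\partial^*G_k}\rho\ \le\ 2\mathbf M(\Sigma)-Q_\Sigma(G_k).\tag{14}$$

*Proof.* Give each of the finitely many homology classes of cycles the separable metric
$$\mathbf d(T,T')=\min\{|G|_0:T'=T+\partial G\}.$$
Consider the countably many closed balls $\mathcal B$ of rational radius centred in a fixed countable dense set. For $l\in\mathbb N$, let $\mathcal A(\mathcal B,l)$ be the set of metrics for which some minimiser $T$ of mass in $\mathcal B$ admits sets satisfying (9) for every $s\in(0,1/l]$.

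We claim that $\mathcal A(\mathcal B,l)$ is closed. Let $g_j\to g$, with corresponding minimisers $T_j$. Their masses are bounded, so a subsequence converges to some $T\in\mathcal B$. For each $T'\in\mathcal B$,
$$\mathbf M_g(T)\le\liminf\mathbf M_{g_j}(T_j)\le\limsup\mathbf M_{g_j}(T_j)\le\mathbf M_g(T').$$
So $T$ is a minimiser, and taking $T'=T$ shows that the masses converge. For fixed $s$, the sets in (9) have bounded perimeter and subconverge. Joint lower semicontinuity of $Q$ gives (9) for $T$, proving the claim.

The boundary of a closed set is nowhere dense. Let $\mathcal G_1$ be the complement of the union of all $\partial\mathcal A(\mathcal B,l)$.

Now take $g$ and $\Sigma$ as in the statement. By the constancy theorem, only finitely many cycles are supported in $\Sigma$. Choose $\mathcal B\ni\Sigma$ so small that $\Sigma$ minimises mass in $\mathcal B$ and no other cycle of $\mathcal B$ is supported in $\Sigma$. Then $g$ belongs to some $\mathcal A(\mathcal B,l)$, and hence to its interior. So for some $\lambda>0$,
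$$g_\lambda=(1+\lambda\rho)^{2/n}g\in\mathcal A(\mathcal B,l).$$
Since $\mathbf M_{g_\lambda}(T)=\mathbf M_g(T)+\lambda\int_T\rho$, the only $g_\lambda$-minimiser in $\mathcal B$ is $\Sigma$. Hence $\Sigma$ is thickenable for $g_\lambda$. Written in terms of $g$, this gives sets $G_k$ with $0<|G_k|\to0$ satisfying the second inequality in (14).

Cut these sets down to $O$ in the metric $g_\lambda$, which preserves that inequality. They remain non-null, because a small non-null set missing a neighbourhood of $\Sigma$ has $Q_\Sigma>2\mathbf M(\Sigma)$. Finally, only finitely many sets have boundary supported in $\Sigma$. So the integral in (14) is positive for large $k$. ∎

**Proof of Theorem A(1).** For $n=2$, solutions of bounded energy and index converge with multiplicity one when the metric is bumpy [CM, LLW], and bumpy metrics are residual [Wh]. So let $n\ge3$ and $g\in\mathcal G_1$. By (7) and (F2) it suffices to show that $S^+=\emptyset$. Suppose $M$ is a component of $S^+$.

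*If $M$ is two-sided,* apply Lemma 8.1 to the hypersurface $\Sigma$ of Proposition 6.1. It gives sets in any neighbourhood of $\Sigma$ with $Q_\Sigma<2m$, contrary to that proposition.

*If $M$ is one-sided,* it is a thickenable local minimiser by Propositions 5.1 and 7.2. Take a small disc $D\Subset\operatorname{Reg}M$ and Fermi coordinates $(y,z)$ near $\overline D\times[-\tau,\tau]$, with $\tau<R$ so small that $d=|z|$ there. Choose a smooth $\rho\ge0$ with zero set $M$ and $\rho\ge z^2$ on this box. Lemma 8.1 gives $\lambda>0$ and sets $G_k\subset\{d<\tau/2\}$. Put
$$\delta_k=2m-Q_M(G_k)>0.$$
By lower semicontinuity, $\delta_k\to0$.

Let $\phi\in C_c^\infty(D;[0,1])$ equal $1$ near a smaller closed disc $\mathcal C$. For $\tau$ small, the field $X=\phi(y)z|z|\partial_z$ satisfies $|X|\le\rho$ and $\operatorname{div}X\ge\phi|z|$. By (14) and the divergence theorem,
$$\delta_k\ge\lambda\int_{G_k}\phi|z|.\tag{15}$$

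Lemma 7.1 assigns a ball to each point of $\mathcal C$. The radii tend to zero uniformly as $k\to\infty$, since $\kappa r^{n+1}\le|G_k|$. By Vitali's covering lemma there is a disjoint subfamily $B_{r_j}(x_j)$ with $\sum r_j^n\ge c$. Here and below, $c>0$ is independent of $k$.

Each of these balls contains volume at least $\kappa r_j^{n+1}$ of $G_k$. For $c$ small, at least half of this amount lies in $\{|z|\ge cr_j\}$. Also $r_j^n\ge\kappa\delta_k$. So (15) gives
$$\delta_k\ge c\lambda\sum_jr_j^{n+2}\ge c\lambda\,\delta_k^{2/n}.$$
This is impossible, because $2/n<1$ and $0<\delta_k\to0$. ∎

## 9. Proof of Theorem A(2)

This is a transversality argument; compare [Sm]. The value $c_\varepsilon(g)$ is continuous in $(g,\varepsilon)$, since nearby energies are comparable with ratio close to one. Hence
$$\mathcal O=\{(g,\varepsilon):c_\varepsilon(g)<E_{\varepsilon,g}(0)\}$$
is open. For each $g$ it contains $(g,\varepsilon)$ for all small $\varepsilon$. On $\mathcal O$, solutions at level $c_\varepsilon$ are nonconstant.

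Let $\mathcal O'\subset\mathcal O$ be the set where these solutions form a single nondegenerate pair $\pm u$. It is open, by elliptic compactness and the implicit function theorem. We claim that, for fixed $\varepsilon$, the slice $\mathcal O'_\varepsilon$ is dense in the slice $\mathcal O_\varepsilon$.

*Nondegeneracy.* Let $u$ be a nonconstant solution, and let $\phi$ lie in the kernel of its linearisation. The derivative of $\sigma E'_{\varepsilon,g}(u)\phi$ with respect to the metric is represented by the tensor
$$\tfrac12\big(\varepsilon\langle du,d\phi\rangle+\varepsilon^{-1}W'(u)\phi\big)g-\varepsilon\,du\odot d\phi.$$
The last term has rank at most $2<n+1$. So if the tensor vanishes identically, both terms vanish, and $W'(u)\phi\equiv0$. Then $\phi$ vanishes on an open set, and $\phi=0$ by unique continuation.

Thus the equation, as a function of $(g,u)$, has surjective differential at every nonconstant solution. The solutions with energy in a small closed interval around $c_\varepsilon$ form a compact set. So surjectivity on that set already holds within some finite-dimensional family of smooth metrics through $g$. By Sard's theorem, there are arbitrarily close metrics for which all solutions with energy near $c_\varepsilon$ are nondegenerate.

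*Distinct energies.* These solutions are now finite in number and vary smoothly with the metric. The derivative of $2\sigma$ times the energy of such a solution $u$ is represented by
$$\Big(\frac\varepsilon2|du|^2+\frac{W(u)}\varepsilon\Big)g-\varepsilon\,du\otimes du.$$
If $u$ and $v$ have the same tensor, the same rank argument gives $du\otimes du=dv\otimes dv$ and $W(u)=W(v)$. Then $|u|=|v|$, and $v=\pm u$ by unique continuation. So a further small perturbation gives distinct pairs $\pm u$ distinct energies. This proves the claim.

Each $\mathcal O_\varepsilon\setminus\mathcal O'_\varepsilon$ is therefore nowhere dense. Let $\mathcal G_2$ be the complement of their union over rational $\varepsilon>0$. For $g\in\mathcal G_2$, the set $I_g=\{\varepsilon:(g,\varepsilon)\in\mathcal O'\}$ is open and contains all small positive rationals. For $\varepsilon\in I_g$, both solutions at level $c_\varepsilon$ are essential, by Proposition 3.2. Intersecting $\mathcal G_2$ with the residual set from part 1 completes the proof. ∎
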